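\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\er}{er}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Volume of bodies of constant width]{An exponential improvement of Schramm's bound\\ for bodies of constant width}
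\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Blaschke--Lebesgue problem asks for the least volume of a convex body of constant width \(2\) in \(\R^n\).
In 1988, Schramm proved that this volume is at least \((\sqrt3-1)^n\) times that of the unit ball.
We show that his bound is exponentially far from the truth, by replacing the factor \((\sqrt3-1)^n\) with \(2^{-1/2}(\sqrt3/2)^n\).
The base thus rises from \(0.732\) to \(0.866\), and known examples show that it cannot exceed \(0.9\).
The proof combines a comparison principle for the volumes of the parallel bodies with a Gaussian estimate for the distance from the farthest point.
It applies to the intersection of congruent balls centered at the points of any set of given diameter.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let \(K\subset\R^n\), with \(n\ge2\), be a convex body of constant width \(2\), that is, one whose distinct parallel supporting hyperplanes are always at distance \(2\).
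Denoting by \(\B\) the closed unit ball, we measure the size of \(K\) through its \emph{effective radius}
\[
\er(K)=\left(\frac{|K|}{|\B|}\right)^{1/n},
\]
which is at most \(1\) by the isodiametric inequality.
The Blaschke--Lebesgue problem asks for the least value \(\rho_n\) of \(\er(K)\) among such bodies.
In the plane, the minimizer is the Reuleaux triangle~\cite{Bla15,Leb14}.
We refer to~\cite{MMO19} for the history of the problem, and to~\cite{DZ26} for recent work on its minimizers in arbitrary dimension.

Here we are concerned with large \(n\).
By Jung's theorem, \(K\) contains a ball of radius \(2-\sqrt2\), so that \(\rho_n\ge0.585\).
In~\cite{Sch88}, Schramm proved the stronger estimate
\begin{equation}
\label{eq:schramm}
\rho_n\ge\sqrt{3+\frac{2}{n+1}}-1>\sqrt3-1=0.732\ldots,
\end{equation}
and asked whether \(\rho_n\) stays away from \(1\).
Arman, Bondarenko, Nazarov, Prymak, and Radchenko~\cite{ABNPR25} showed that it does, by constructing bodies with \(\er(K)<0.9\) in all large dimensions.
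Bounds of the same exponential type have since been obtained on the sphere~\cite{HPS26}.
To the best of our knowledge, however, the base \(\sqrt3-1\) in~\eqref{eq:schramm} has never been improved, and it was open whether it is the true one.
We prove that it is not, and we remove about four fifths of the gap between the two bounds.

\begin{mainthm}
Let \(K\subset\R^n\), with \(n\ge2\), be a convex body of constant width \(2\).
Then,
\begin{equation}
\label{eq:main}
|K|\ge\frac1{\sqrt2}\left(\frac{\sqrt3}{2}\right)^{n}|\B|.
\end{equation}
More generally, \eqref{eq:main} holds whenever \(K\) is the intersection of the closed balls of radius \(2\) centered at the points of a nonempty set of diameter at most \(2\).
\end{mainthm}

Inequality~\eqref{eq:main} is stronger than~\eqref{eq:schramm} for every \(n\ge6\).
Together with the examples of~\cite{ABNPR25}, it confines the minimal effective radius to a short interval.

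\begin{maincor}
One has \(\liminf_{n\to\infty}\rho_n\ge\sqrt3/2\).
In particular, \(0.866<\rho_n<0.9\) for all sufficiently large \(n\).
\end{maincor}

We do not determine the exact asymptotic value of \(\rho_n\), nor do we prove that \(\rho_n\) converges.
The constant \(\sqrt3/2\) has been chosen for its simplicity, and our argument gives slightly more, see Remark~\ref{rem:parameters}.

The Main Theorem is a particular case of an estimate for intersections of balls of any radius \(r>\sqrt2\), see Theorem~\ref{thm:radii}.
This is also the generality of~\cite{Sch88}, whose bound for the effective radius tends to \(\sqrt{r^2-1}-1\) as \(n\to\infty\).
When \(\varepsilon=r^2-2\) is small, this quantity is of order \(\varepsilon\).
We show that the right order is \(\sqrt\varepsilon\), up to a logarithmic factor, see Section~\ref{sec:jung}.
Intersections of congruent balls are also the subject of the reverse isoperimetric inequality recently proved by Drach and Tatarko~\cite{DT26}, in which the surface area is prescribed instead of the diameter of the set of centers.

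One step of our proof resembles the comparison principle used by Bartoli and Saracco~\cite[Lem.~4.1]{BS26} to classify the geometries in which Talenti's P\'olya--Szeg\H{o} principle holds.
They embed a set in a family whose boundaries move at unit speed, bound the derivative of the volume by a profile \(I\), and integrate \(1/I\) to compare the family with a model one.
Following them, we use such a family, the sublevel sets of the distance \(f\) from the farthest point of \(K\), which are the parallel bodies of \(K\); our comparison with the dilates of \(K\) is a consequence of the Brunn--Minkowski inequality.
It reduces the problem to a lower bound for a Gaussian average over all the parallel bodies, and this bound is the new ingredient of the paper.

The other tools have the following origin.
The passage from \(K\) to an intersection of balls is Schramm's.
The Gaussian average is the analogue, for farthest points, of the Wills functional~\cite{Had75,Vit96}.
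We represent it by means of F\"ollmer's drift~\cite{Fol85}, as in~\cite{Bor00,BD98,Leh13}, and we follow the Hessian of the value function along the process, much as one follows the covariance in stochastic localization~\cite{Eld13}.

\subsection*{Plan of the paper and strategy of the proof}
Section~\ref{sec:setting} fixes the notation and lists the classical results that we use.

In Section~\ref{sec:comparison}, we compare the volumes of the sublevel sets of \(f\) with the solution of \(V'=I(V)\), see Lemma~\ref{lem:comparison}.
We deduce that, for a suitable \(\beta>0\), the volume of a given sublevel set controls the integral of \(e^{-\beta f^2/2}\), see Proposition~\ref{prop:upper}.

In Section~\ref{sec:gaussian}, we bound this integral from below, see Proposition~\ref{prop:gaussian}.
Its logarithm is estimated through a martingale which ends at a smoothed version of the farthest point from a random point, see Lemma~\ref{lem:drift}.
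We run two copies of this martingale, driven by negatively correlated Brownian motions, and we use that their endpoints are no farther apart than the diameter.
Independent copies only give Jung's bound, and exactly opposite ones give the base \(0.82\).
The base \(\sqrt3/2\) comes from an intermediate correlation which weakens with time, and from the convexity of \(f^2-\|\cdot\|^2\), which limits how much of the fluctuation can be odd in the noise, see Lemma~\ref{lem:coupling}.

The two estimates are put together in Section~\ref{sec:volume}, where the Main Theorem is proved.
Section~\ref{sec:jung} deals with radii close to \(\sqrt2\).

\section{Setting and preliminaries}
\label{sec:setting}

\subsection{Notation}
We write \(|\cdot|\) for the Lebesgue measure, and \(\langle\cdot,\cdot\rangle\) and \(\|\cdot\|\) for the Euclidean scalar product and norm.
For matrices and tensors, these are the Hilbert--Schmidt ones.
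In all that follows, \(S\subset\R^n\) is a nonempty compact set, and
\begin{equation}
\label{eq:f}
f(y)=\max_{x\in S}\|y-x\|,
\qquad
S^r=\{f\le r\}=\bigcap_{x\in S}(x+r\B),
\qquad
w(r)=|S^r|.
\end{equation}
The function \(f\) is convex and \(1\)-Lipschitz, and its minimum \(r_S\) is the circumradius of \(S\).
Thus, \(S^r\) is empty for \(r<r_S\), and it is a convex body with nonempty interior for \(r>r_S\).

\begin{lemma}[Parallel bodies]
\label{lem:width}
Let \(S=K\) be a convex body of constant width \(2\).
Then, \(\diam K=2\), and \(f-2\) is the signed distance from \(\partial K\), negative inside \(K\).
In particular, the set \(S^r\) equals \(K\) for \(r=2\).
\end{lemma}

\begin{proof}
The diameter of a convex body is its largest width.
The support function \(h_K\) satisfies \(h_K(u)+h_K(-u)=2\) for all unit vectors \(u\), whence
\[
f(y)=\max_{\|u\|=1}\bigl(\langle y,u\rangle+h_K(-u)\bigr)
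=2+\max_{\|u\|=1}\bigl(\langle y,u\rangle-h_K(u)\bigr).
\]
The last maximum is the signed distance of \(y\) from \(\partial K\).
\end{proof}

Our estimates depend on two parameters, \(a>1\) and \(q\in(0,1]\), through
\begin{equation}
\label{eq:omega}
\omega_q(s)=\min\left\{s+q,\ 2s+q-q^2,\ \frac{2s}{q}\right\},
\qquad s>0,
\end{equation}
and
\begin{equation}
\label{eq:Theta}
\Theta(a,q)=\exp\left(-\int_{1-1/a}^{1}\frac{\dd s}{\omega_q(s)}\right).
\end{equation}
The minimum in~\eqref{eq:omega} is attained by the first term for \(s\ge q^2\), by the second one for \(q^2/2\le s\le q^2\), and by the third one for \(s\le q^2/2\).
If \(1-1/a\le q^2/2\), the integral in~\eqref{eq:Theta} therefore equals
\[
\log\frac1q+\frac12\log(1+q)+\frac q2\log\frac{aq^2}{2(a-1)},
\]
so that
\begin{equation}
\label{eq:Theta-explicit}
\Theta(a,q)=\frac{q}{\sqrt{1+q}}\left(\frac{2(a-1)}{aq^2}\right)^{q/2},
\qquad\text{if }1-\frac1a\le\frac{q^2}{2}.
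\end{equation}

\subsection{Known results}
Besides It\^o's formula, and the existence and uniqueness of strong solutions of stochastic differential equations with Lipschitz coefficients, we rely on the following facts.

\begin{enumerate}[label=\textup{(K\arabic*)}, ref=\textup{(K\arabic*)}, leftmargin=*]
\item\label{k:BM}
\emph{Brunn--Minkowski inequality}~\cite[Sect.~7.1]{Sch14}: for convex bodies \(A_0,A_1\subset\R^n\) and \(\lambda\in[0,1]\), one has
\[
|(1-\lambda)A_0+\lambda A_1|^{1/n}\ge(1-\lambda)|A_0|^{1/n}+\lambda|A_1|^{1/n}.
\]
\item\label{k:Jung}
\emph{Jung's theorem}, see~\cite{MMO19}: if \(\diam S\le2\), then \(r_S^2\le 2n/(n+1)<2\).
\item\label{k:Prekopa}
\emph{Pr\'ekopa's theorem}~\cite{Pre73}: the convolution of two log-concave functions, if finite, is log-concave.
\item\label{k:chaos}
\emph{Wiener--It\^o expansion}~\cite[Sect.~1.1]{Nua06}: let \(W\) be a standard Brownian motion in \(\R^n\) on \([0,1]\), and let \(F(W)\) be a square-integrable functional of \(W\) with values in a Euclidean space.
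Then,
\[
F(W)=\E F(W)+\sum_{j\ge1}J_j(g_j;W)\qquad\text{in }L^2,
\]
where \(J_j(g_j;W)\) is the \(j\)-fold iterated It\^o integral of a deterministic tensor-valued kernel \(g_j\) on \(\Delta_j=\{0<t_1<\dots<t_j<1\}\).
The terms are mutually orthogonal, and \(\E\|J_j(g_j;W)\|^2=\int_{\Delta_j}\|g_j\|^2\).
\item\label{k:Stirling}
\emph{Stirling--Binet formula}: for \(x>0\), one has
\[
\Gamma(x+1)=\sqrt{2\pi x}\,(x/e)^x\,e^{\mu(x)},
\]
where \(\mu\) is a decreasing function.
\end{enumerate}

\section{Comparison along the parallel bodies}
\label{sec:comparison}

Since \(\|\nabla f\|=1\) a.e., the boundaries of the sets \(S^s\) move at unit normal speed, and \(w'\) is their perimeter.
We fix one of these sets, \(S^r\), and take as a profile \(I(v)\) the perimeter of its dilate of volume \(v\).
The inequalities between \(w'\) and \(I(w)\) then come from the Brunn--Minkowski inequality, and we integrate them as in~\cite[Lem.~4.1]{BS26}.

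\begin{lemma}[Comparison with the dilates]
\label{lem:comparison}
For every \(r>r_S\), there exists \(h>0\) such that
\begin{equation}
\label{eq:comparison}
w(s)\le w(r)\left(1+\frac{s-r}{h}\right)_+^n,
\qquad\forall\,s\in\R.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step~1: The differential inequalities.}
As \(f\) is convex, we have
\[
(1-\lambda)S^{s_0}+\lambda S^{s_1}\subset S^{(1-\lambda)s_0+\lambda s_1},
\qquad s_0,s_1>r_S,\quad\lambda\in[0,1].
\]
By~\ref{k:BM}, the positive function \(w^{1/n}\) is concave on \((r_S,+\infty)\).It diverges at \(+\infty\), so that its right derivative at \(r\) is positive and finite, and we write this derivative as \(w(r)^{1/n}/h\), with \(h>0\).
We set
\[
I(v)=\frac nh\,w(r)^{1/n}\,v^{1-1/n},
\qquad v>0.
\]
The function \(w\) is locally Lipschitz on \((r_S,+\infty)\), and, as the derivative of \(w^{1/n}\) is nonincreasing,
\begin{equation}
\label{eq:ode}
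w'\ge I(w)\quad\text{a.e.\ in }(r_S,r),
\qquad
w'\le I(w)\quad\text{a.e.\ in }(r,+\infty).
\end{equation}

\medskip
\textit{Step~2: Integration.}
Let
\[
\Lambda(v)=\int_{w(r)}^{v}\frac{\dd u}{I(u)}=h\left[\left(\frac{v}{w(r)}\right)^{1/n}-1\right].
\]
By~\eqref{eq:ode}, the function \(s\mapsto\Lambda(w(s))-(s-r)\) is nondecreasing on \((r_S,r]\) and nonincreasing on \([r,+\infty)\), and it vanishes at \(r\).
Hence, \(\Lambda(w(s))\le s-r\) for all \(s>r_S\), which is~\eqref{eq:comparison} in this range.
The case \(s=r_S\) follows by the monotonicity of \(w\), and \(w(s)=0\) for \(s<r_S\).
\end{proof}

As a consequence, one member of the family controls a Gaussian average over all of them.

\begin{proposition}[Upper bound for the Gaussian integral]
\label{prop:upper}
For every \(r>r_S\), there exists \(\beta>0\) such that
\begin{equation}
\label{eq:upper}
\int_{\R^n}e^{-\beta f^2/2}\,\dd y\le\frac{n!\,e^n}{n^n}\,e^{-\beta r^2/2}\,|S^r|.
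\end{equation}
\end{proposition}

\begin{proof}
Let \(h\) be given by Lemma~\ref{lem:comparison}, and let \(\beta=n/(rh)\).
From \(f^2\ge r^2+2r(f-r)\) and Fubini's theorem, we obtain
\[
e^{\beta r^2/2}\int_{\R^n}e^{-\beta f^2/2}\,\dd y
\le\int_{\R^n}e^{-n(f-r)/h}\,\dd y
=\frac nh\int_{\R}e^{-n(s-r)/h}\,w(s)\,\dd s.
\]
By~\eqref{eq:comparison} and the substitution \(\xi=1+(s-r)/h\), the last term is at most
\[
w(r)\,n\int_0^{+\infty}e^{-n(\xi-1)}\xi^n\,\dd\xi=w(r)\,\frac{n!\,e^n}{n^n}.
\qedhere
\]
\end{proof}

\section{A Gaussian estimate for the farthest distance}
\label{sec:gaussian}

This section is devoted to the opposite bound, which depends on \(S\) only through its diameter.
The function \(\Theta\) is the one in~\eqref{eq:Theta}.

\begin{proposition}[Lower bound for the Gaussian integral]
\label{prop:gaussian}
Assume that \(\diam S\le d\).
Then, for all \(a>1\) and \(q\in(0,1]\),
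\begin{equation}
\label{eq:gaussian}
(2\pi)^{-n/2}\int_{\R^n}e^{-f^2/2}\,\dd y\ge e^{-ad^2/4}\,\Theta(a,q)^{n/2}.
\end{equation}
\end{proposition}

Below, \(W\) and \(\widetilde W\) are independent standard Brownian motions in \(\R^n\) on \([0,1]\).
Given a continuous function \(\theta\colon[0,1]\to[0,1]\), we let
\begin{equation}
\label{eq:coupling}
W^\theta_t=-\int_0^t\theta(\tau)\,\dd W_\tau+\int_0^t\sqrt{1-\theta(\tau)^2}\,\dd\widetilde W_\tau.
\end{equation}
This is again a standard Brownian motion, and the covariation of the \(i\)-th component of \(W\) with the \(j\)-th component of \(W^\theta\) has density \(-\theta(t)\,\delta_{ij}\).
For \(\theta\equiv1\), we have \(W^\theta=-W\).

\subsection{Negatively correlated copies}
The following lemma says that a positive semidefinite random matrix keeps some overlap with a negatively correlated copy of itself, unless its second moment is large.

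\begin{lemma}[Overlap of two copies]
\label{lem:coupling}
Let \(q\in(0,1]\), and let \(\theta\colon[0,1]\to[0,q]\) be continuous.
Let \(F\) be a square-integrable functional of Brownian motion with values in the symmetric positive semidefinite matrices, and set \(C=F(W)\) and \(C'=F(W^\theta)\).
Then, for every \(s>0\),
\begin{equation}
\label{eq:overlap}
s\,\E\|C\|^2+\min\left\{q,\frac{2s}{q}\right\}\E\langle C,C'\rangle\ge\omega_q(s)\,\|\E C\|^2.
\end{equation}
\end{lemma}

\begin{proof}
We set \(b=\|\E C\|^2\) and \(m=\E\|C\|^2\), so that \(m\ge b\).

\medskip
\textit{Step~1: The odd part.}
Let \(g_j\) be the kernels of \(F\) in~\ref{k:chaos}, and let
\[
m_{\mathrm{odd}}=\sum_{j\text{ odd}}\int_{\Delta_j}\|g_j\|^2\le m-b.
\]
Applying It\^o's isometry repeatedly, we see that \(J_j(g_j;W)\) and \(J_l(g_l;W^\theta)\) are orthogonal for \(j\ne l\), and that
\begin{equation}
\label{eq:mehler}
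\E\langle C,C'\rangle=b+\sum_{j\ge1}(-1)^j\int_{\Delta_j}\theta(t_1)\cdots\theta(t_j)\,\|g_j\|^2.
\end{equation}
As \(0\le\theta\le q\le1\), the right-hand side is at least \(b-q\,m_{\mathrm{odd}}\).
The same identity with \(\theta\equiv1\) reads
\[
\E\langle F(W),F(-W)\rangle=m-2m_{\mathrm{odd}}.
\]
The scalar product of two positive semidefinite matrices is nonnegative, whence \(m_{\mathrm{odd}}\le m/2\).
We conclude that
\begin{equation}
\label{eq:odd}
\E\langle C,C'\rangle\ge b-q\min\{m-b,\,m/2\}.
\end{equation}

\medskip
\textit{Step~2: Minimization in \(m\).}
Let \(\vartheta=\min\{q,2s/q\}\).
By~\eqref{eq:odd}, the left-hand side of~\eqref{eq:overlap} is at least
\[
\phi(m)=sm+\vartheta b-q\vartheta\min\{m-b,\,m/2\}.
\]
The function \(\phi\) is affine on \([b,2b]\), and it is nondecreasing on \([2b,+\infty)\), because \(q\vartheta\le2s\).
Therefore,
\[
\phi(m)\ge\min\{\phi(b),\phi(2b)\}=b\,\min\{s+\vartheta,\ 2s+\vartheta-q\vartheta\}.
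\]
The last minimum equals \(\min\{s+q,\,2s+q-q^2\}\) if \(\vartheta=q\), and it equals \(2s/q\) if \(\vartheta=2s/q\).
In either case, it is at least \(\omega_q(s)\).
\end{proof}

\subsection{The martingale of the farthest point}
We can write \(f(y)^2/2=\|y\|^2/2+\psi(y)\), where
\[
\psi(y)=\max_{x\in S}\left(\tfrac12\|x\|^2-\langle x,y\rangle\right)
\]
is convex.
Thus, the left-hand side of~\eqref{eq:gaussian} equals \(\E e^{-\psi(W_1)}\).
To work with smooth functions, we fix a dense sequence \((x_i)_{i\ge1}\) in \(S\), possibly with repetitions, and, for \(k\ge1\), we let
\[
\ell_i(y)=\tfrac12\|x_i\|^2-\langle x_i,y\rangle,
\qquad
\psi_k=\frac1k\log\sum_{i=1}^ke^{k\ell_i}.
\]
Each \(\psi_k\) is smooth and convex, and its derivatives of positive order are bounded.
Since \(\psi_k\to\psi\) pointwise and \(\psi_k\ge\ell_1\), dominated convergence gives
\begin{equation}
\label{eq:limit}
\lim_{k\to\infty}\E e^{-\psi_k(W_1)}=(2\pi)^{-n/2}\int_{\R^n}e^{-f^2/2}\,\dd y.
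\end{equation}

Let \(k\) be fixed.
We introduce the probability weights \(\pi_i=e^{k(\ell_i-\psi_k)}\), for \(i=1,\dots,k\), and the corresponding mean and variance of the points \(x_i\),
\begin{equation}
\label{eq:p-v}
p=\sum_{i=1}^k\pi_i\,x_i=-\nabla\psi_k,
\qquad
v=\sum_{i=1}^k\pi_i\,\|x_i-p\|^2.
\end{equation}
These are bounded functions on \(\R^n\), and they enjoy two elementary properties.
First, as \(\psi_k=\sum_i\pi_i\ell_i-\frac1k\sum_i\pi_i\log\pi_i\), we have
\begin{equation}
\label{eq:psi-upper}
\psi_k(y)\le\tfrac12\|p(y)\|^2+\tfrac12v(y)-\langle p(y),y\rangle+\frac{\log k}{k}.
\end{equation}
Second, if \(\diam S\le d\), then, for all \(y,y'\in\R^n\),
\begin{equation}
\label{eq:diameter}
\|p(y)-p(y')\|^2+v(y)+v(y')=\sum_{i,j=1}^k\pi_i(y)\,\pi_j(y')\,\|x_i-x_j\|^2\le d^2.
\end{equation}

We next define
\[
U(t,y)=-\log\E e^{-\psi_k(y+W_{1-t})},
\qquad(t,y)\in[0,1]\times\R^n.
\]
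Every derivative of \(e^{-\psi_k}\) is bounded by a constant multiple of \(e^{-\psi_k}\).
It follows that \(U\) is smooth, and that its spatial derivatives of positive order are bounded on \([0,1]\times\R^n\).
Since \(e^{-U}\) solves the backward heat equation, we have
\begin{equation}
\label{eq:HJ}
\partial_tU+\tfrac12\Delta U=\tfrac12\|\nabla U\|^2,
\qquad
U(1,\cdot)=\psi_k.
\end{equation}
Moreover, \(U(t,\cdot)\) is convex, by~\ref{k:Prekopa}.
Let \(Y\) be the strong solution of
\begin{equation}
\label{eq:SDE}
\dd Y_t=\dd W_t-\nabla U(t,Y_t)\,\dd t,
\qquad Y_0=0,
\end{equation}
and let
\begin{equation}
\label{eq:P-C}
P_t=-\nabla U(t,Y_t),
\qquad
C_t=D^2U(t,Y_t).
\end{equation}
For each \(t\), the matrix \(C_t\) is a bounded, symmetric, and positive semidefinite functional of \(W\).
The point \(P_0\) is deterministic, and \(P_1=p(Y_1)\) by~\eqref{eq:p-v}.

\begin{lemma}[Cost of the drift]
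\label{lem:drift}
One has
\begin{equation}
\label{eq:martingale}
P_t=P_0-\int_0^tC_\tau\,\dd W_\tau,
\qquad t\in[0,1],
\end{equation}
and
\begin{equation}
\label{eq:cost}
-\log\E e^{-\psi_k(W_1)}
\le
\int_0^1\left(\tr\E C_t+\frac t2\,\E\|C_t\|^2\right)\dd t+\frac12\,\E v(Y_1)+\frac{\log k}{k}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating~\eqref{eq:HJ} in space, we get \(\partial_t\nabla U+\frac12\Delta\nabla U=D^2U\,\nabla U\).
Hence, the drift in It\^o's formula for \(\nabla U(t,Y_t)\) vanishes, and~\eqref{eq:martingale} follows.
In particular, \(P\) is a martingale.

By~\eqref{eq:HJ} and~\eqref{eq:SDE}, the drift of \(U(t,Y_t)\) is \(-\frac12\|P_t\|^2\).
Taking expectations, we obtain
\begin{equation}
\label{eq:value}
-\log\E e^{-\psi_k(W_1)}=U(0,0)=\E\psi_k(Y_1)+\frac12\int_0^1\E\|P_t\|^2\,\dd t.
\end{equation}
Since \(Y_1=W_1+\int_0^1P_t\,\dd t\), the martingale property and~\eqref{eq:martingale} give
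\[
\E\langle P_1,Y_1\rangle=-\int_0^1\tr\E C_t\,\dd t+\int_0^1\E\|P_t\|^2\,\dd t.
\]
We now use~\eqref{eq:psi-upper} with \(y=Y_1\) in~\eqref{eq:value}, and find
\[
U(0,0)\le\int_0^1\tr\E C_t\,\dd t+\frac12\int_0^1\bigl(\E\|P_1\|^2-\E\|P_t\|^2\bigr)\,\dd t+\frac12\,\E v(Y_1)+\frac{\log k}{k}.
\]
By It\^o's isometry, \(\E\|P_1\|^2-\E\|P_t\|^2=\int_t^1\E\|C_\tau\|^2\,\dd\tau\), and~\eqref{eq:cost} follows from Fubini's theorem.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gaussian}}
Fix \(k\ge1\), and let
\[
s(t)=1-\frac ta>0,
\qquad
\theta(t)=\min\left\{q,\frac{2s(t)}{q}\right\},
\qquad t\in[0,1].
\]
Let \(Y'\) solve~\eqref{eq:SDE} with \(W\) replaced by the Brownian motion \(W^\theta\) of~\eqref{eq:coupling}, and define \(P'\) and \(C'\) from \(Y'\) as in~\eqref{eq:P-C}.
By strong uniqueness, \((Y',P',C')\) is the same functional of \(W^\theta\) as \((Y,P,C)\) is of \(W\).
In particular, the two triples have the same law, and \(P'_0=P_0\).

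\medskip
\textit{Step~1: The diameter constraint.}
By~\eqref{eq:martingale},
\[
P_1-P_1'=-\int_0^1C_t\,\dd W_t+\int_0^1C'_t\,\dd W^\theta_t,
\]
so that, by It\^o's isometry,
\[
\E\|P_1-P_1'\|^2=2\int_0^1\bigl(\E\|C_t\|^2+\theta(t)\,\E\langle C_t,C_t'\rangle\bigr)\,\dd t.
\]
Taking the expectation of~\eqref{eq:diameter} with \(y=Y_1\) and \(y'=Y_1'\), we thus get
\begin{equation}
\label{eq:constraint}
\int_0^1\bigl(\E\|C_t\|^2+\theta(t)\,\E\langle C_t,C_t'\rangle\bigr)\,\dd t+\E v(Y_1)\le\frac{d^2}{2}.
\end{equation}

\medskip
\textit{Step~2: A bound at each time.}
We multiply~\eqref{eq:constraint} by \(a/2\) and combine it with~\eqref{eq:cost}.
The term \(\E v(Y_1)\ge0\) appears with the coefficient \((1-a)/2<0\), and can be dropped.
As \(a-t=a\,s(t)\), we are left with
\begin{equation}
\label{eq:combined}
-\log\E e^{-\psi_k(W_1)}\le\frac{ad^2}{4}+\int_0^1R(t)\,\dd t+\frac{\log k}{k},
\end{equation}
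where
\[
R(t)=\tr\E C_t-\frac a2\Bigl(s(t)\,\E\|C_t\|^2+\theta(t)\,\E\langle C_t,C_t'\rangle\Bigr).
\]
Since \(0\le\theta\le q\), Lemma~\ref{lem:coupling} applies to \(C_t\) and \(C_t'\), with \(s=s(t)\).
Together with the inequality \(\tr\E C_t\le\sqrt n\,\|\E C_t\|\), it yields
\begin{equation}
\label{eq:R}
R(t)\le\sqrt n\,\|\E C_t\|-\frac a2\,\omega_q(s(t))\,\|\E C_t\|^2\le\frac{n}{2a\,\omega_q(s(t))}.
\end{equation}

\medskip
\textit{Step~3: Conclusion.}
By~\eqref{eq:R}, the substitution \(s=s(t)\), and~\eqref{eq:Theta},
\[
\int_0^1R(t)\,\dd t\le\frac n2\int_{1-1/a}^1\frac{\dd s}{\omega_q(s)}=-\frac n2\log\Theta(a,q).
\]
We insert this in~\eqref{eq:combined} and let \(k\to\infty\).
In view of~\eqref{eq:limit}, we obtain~\eqref{eq:gaussian}.
\qed

\section{Volume bounds}
\label{sec:volume}

\subsection{Intersections of balls}
Propositions~\ref{prop:upper} and~\ref{prop:gaussian} bound the same integral from opposite sides, and this gives the following estimate.

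\begin{theorem}
\label{thm:radii}
Assume that \(\diam S\le2\), and let \(r>\sqrt2\).
Then, for all \(a\in(1,r^2/2)\) and \(q\in(0,1]\),
\begin{equation}
\label{eq:radii}
|S^r|\ge\frac1{\sqrt2}\,\Bigl((r^2-2a)\,\Theta(a,q)\Bigr)^{n/2}\,|\B|.
\end{equation}
\end{theorem}

\begin{proof}
By~\ref{k:Jung}, we have \(r>r_S\), so that Proposition~\ref{prop:upper} provides \(\beta>0\) for which~\eqref{eq:upper} holds.
Let us write \(\Theta=\Theta(a,q)\) and \(\delta=r^2-2a>0\).
The set \(\sqrt\beta\,S\) has diameter at most \(2\sqrt\beta\).
Applying Proposition~\ref{prop:gaussian} to it and changing variables, we get
\[
\int_{\R^n}e^{-\beta f^2/2}\,\dd y\ge\left(\frac{2\pi\Theta}{\beta}\right)^{n/2}e^{-a\beta}.
\]
By~\eqref{eq:upper}, it follows that
\[
|S^r|\ge\frac{n^n}{n!\,e^n}\left(\frac{2\pi\Theta}{\beta}\right)^{n/2}e^{\beta\delta/2}
\ge\frac{n^n}{n!\,e^n}\left(\frac{2\pi e}{n}\right)^{n/2}(\delta\,\Theta)^{n/2},
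\]
because \(\beta\mapsto\beta^{-n/2}e^{\beta\delta/2}\) attains its minimum at \(\beta=n/\delta\).
Finally, recalling that \(|\B|=\pi^{n/2}/\Gamma(n/2+1)\), by~\ref{k:Stirling} we have
\[
\frac{n^n}{n!\,e^n}\left(\frac{2\pi e}{n}\right)^{n/2}\frac{1}{|\B|}
=\frac{e^{-\mu(n)}}{\sqrt{2\pi n}}\,\sqrt{\pi n}\,e^{\mu(n/2)}
\ge\frac1{\sqrt2}.
\qedhere
\]
\end{proof}

\subsection{Proof of the Main Theorem}
Replacing the set of centers with its closure changes neither its diameter nor the intersection of the balls.
By Lemma~\ref{lem:width}, it is therefore enough to prove~\eqref{eq:main} for \(K=S^r\), with \(r=2\) and \(S\) compact of diameter at most \(2\).
We apply Theorem~\ref{thm:radii} with
\[
a=\frac65,
\qquad
q=\frac23.
\]
Since \(1-1/a=1/6\le2/9=q^2/2\), formula~\eqref{eq:Theta-explicit} holds, and
\[
(4-2a)\,\Theta(a,q)=\frac85\cdot\frac{2}{\sqrt{15}}\left(\frac34\right)^{1/3}
=\left(\frac{256}{375}\right)^{1/2}\left(\frac34\right)^{1/3}.
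\]
This number is larger than \(3/4\) if and only if \((256/375)^3>(3/4)^4\), that is, if and only if \(2^{32}>81\cdot375^3\).
The latter is true, as \(2^{32}=4\,294\,967\,296\) and \(81\cdot375^3=4\,271\,484\,375\).
Hence, \eqref{eq:radii} implies~\eqref{eq:main}.
\qed

\medskip
The Corollary follows from the resulting bound \(\rho_n\ge2^{-1/(2n)}\sqrt3/2\) and from~\cite{ABNPR25}.
This bound increases with \(n\), whereas the one in~\eqref{eq:schramm} decreases.
For \(n=6\), they are \(0.817\ldots\) and \(0.812\ldots\), respectively, which justifies the comparison made in Section~\ref{sec:intro}.

\begin{remark}[Choice of the parameters]
\label{rem:parameters}
For \(r=2\), the base of the exponential in~\eqref{eq:radii} is the square root of \((4-2a)\,\Theta(a,q)\).
As \(q\to0^+\), the two copies become independent and \(\Theta(a,q)\to1-1/a\); the best choice is then \(a=\sqrt2\), which gives the inradius bound \(2-\sqrt2\).
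For \(q=1\), we have \(\omega_1(s)=2s\) and \(\Theta(a,1)=\sqrt{1-1/a}\), and \(a=1.28\) gives the base \(0.820\ldots\), already larger than Schramm's.
The choice \(a=11/9\) and \(q=7/10\) gives \(0.867\ldots\), which appears numerically to be very close to the best that~\eqref{eq:radii} allows.
\end{remark}

\section{Radii close to \texorpdfstring{\(\sqrt2\)}{the Jung radius}}
\label{sec:jung}

We end by looking at \(S^r\) when \(r\) is slightly larger than the limit \(\sqrt2\) of Jung's radius.
For a body of constant width \(2\), these sets are inner parallel bodies, by Lemma~\ref{lem:width}.
With \(r^2=2+\varepsilon\), the bound of~\cite{Sch88} for their effective radius is, in large dimension, \(\sqrt{1+\varepsilon}-1\le\varepsilon/2\).
Theorem~\ref{thm:radii} halves the exponent of \(\varepsilon\).

\begin{corollary}
\label{cor:jung}
Assume that \(\diam S\le2\), and let \(r^2=2+\varepsilon\), with \(0<\varepsilon\le1/14\).
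Then,
\[
\er(S^r)\ge2^{-\frac1{2n}}\sqrt{\frac{\varepsilon}{5\log(1+4/\varepsilon)}}.
\]
\end{corollary}

\begin{proof}
Let \(L=\log(1+4/\varepsilon)\ge\log57>4\), and choose \(a=1+\varepsilon/4\) and \(q=1/L\).
Then, \(r^2-2a=\varepsilon/2\) and \(1-1/a=e^{-L}\).
Since \(e^L\ge2L^2\) for \(L\ge4\), we have \(1-1/a\le q^2/2\), and~\eqref{eq:Theta-explicit} gives
\[
\Theta(a,q)=\frac{q}{\sqrt{1+q}}\bigl(2L^2e^{-L}\bigr)^{q/2}\ge\frac{1}{\sqrt{2e}\,L}.
\]
As \(2\sqrt{2e}<5\), the claim follows from~\eqref{eq:radii}.
\end{proof}

The exponent \(1/2\) cannot be lowered, as the regular simplex shows.

\begin{example}[Vertices of a regular simplex]
\label{ex:simplex}
Let \(e_1,\dots,e_n\) be the canonical basis of \(\R^n\), let \(S=\{\sqrt2\,e_1,\dots,\sqrt2\,e_n\}\), which has diameter \(2\), and let \(c\) be the barycenter of \(S\).
For every \(y\in\R^n\),
\[
f(y)^2\ge\frac1n\sum_{i=1}^n\|y-\sqrt2\,e_i\|^2=\|y-c\|^2+2-\frac2n.
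\]
Hence, for \(r^2=2+\varepsilon\), the set \(S^r\) lies in a ball of radius \(\sqrt{\varepsilon+2/n}\).
Together with Corollary~\ref{cor:jung}, this shows that, as \(n\to\infty\), the least effective radius of \(S^r\) among sets of diameter \(2\) is \(\sqrt\varepsilon\), up to a factor of order at most \(\sqrt{\log(1/\varepsilon)}\).
\end{example}

\end{document}
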